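\documentclass[a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm,fullpage,enumerate}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newcommand{\eg}{\mathrm{eg}}
\newcommand{\del}{\mathrm{del}}

\title{Polynomial genus-mimicking networks\\ and kernels for deletion to bounded genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the problem of deleting $k$ vertices from a graph so that its Euler genus becomes at most $g$ has a randomized kernel of size $(k+g)^{O(1)}$. The input graph is arbitrary, $g$ is part of the input, and the exponent is an absolute constant. In particular, \textsc{Euler Genus} has a polynomial kernel. The main ingredient is an exact mimicking network. A planar graph with $a$ terminals can be replaced, in deterministic polynomial time, by a planar graph with $(a+g)^{O(1)}$ vertices that gives the same optimum whatever graph is attached to the terminals. The proof describes an optimal solution by a system of curves, shows by surgery on the surface that this system expands, and locates its branch points by colour coding on all distance scales at once.
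\end{abstract}

\section{Introduction}

A \emph{kernelization} shrinks an instance of a parameterized problem, in polynomial time, to an equivalent instance whose size is bounded in the parameter. Several of the central questions in the area~\cite{FLSZ} ask whether a graph can be shrunk to polynomial size without disturbing any of the exponentially many ways of cutting it. One group of such questions concerns separation problems like \textsc{Multiway Cut}. Another concerns vertex deletion to a minor-closed class. The two are linked, since \textsc{Vertex Multiway Cut} on planar graphs reduces to deletion to planar graphs~\cite{JPvL}.

Deletion to a minor-closed class has a polynomial kernel when the class has bounded treewidth~\cite{FLMS}. The basic classes of unbounded treewidth are those defined by surfaces. Let $\eg(G)$ denote the Euler genus of a graph $G$. The input to \textsc{Genus Vertex Deletion} is a graph $G$ and integers $k$ and $g$, and the question is whether $\eg(G-S)\le g$ for some set $S$ of at most $k$ vertices. The case $k=0$ is \textsc{Euler Genus}, and the case $g=0$ is \textsc{Vertex Planarization}. All three problems are FPT~\cite{KP,Mohar,MS,JLS}. For \textsc{Vertex Planarization}, Jansen and W{\l}odarczyk~\cite{JW} gave a 510-approximate kernel of polynomial size, and named the existence of an exact one as one of the main open problems in kernelization.

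We give an exact kernel for the general problem whose size is polynomial in $k$ and $g$ together. Nearby problems behave differently. Unless $\mathrm{NP}\subseteq\mathrm{coNP/poly}$, \textsc{Crossing Number} has no polynomial kernel~\cite{HD}, and the exponent of a kernel for deletion to treewidth $\eta$ must grow with $\eta$~\cite{GJLS}.

\subsection{Mimicking networks and planar sparsifiers}

A \emph{terminal network} is a graph $J$ with a set $T\subseteq V(J)$ of terminals. A mimicking network is a smaller graph on the same terminals that answers some family of queries in the same way. Kratsch and Wahlstr\"om~\cite{KW} gave mimicking networks for minimum cuts, of size cubic in the total capacity of the terminals. Wahlstr\"om~\cite{W} introduced \emph{multicut-mimicking networks}, which preserve the minimum multiway cut for every partition of $T$. He obtained networks of quasipolynomial size, and from them a quasipolynomial kernel for \textsc{Edge Multiway Cut}. Eiben, Sharma and Wahlstr\"om~\cite{ESW} recently extended this to vertex cuts. On planar graphs, polynomial kernels for multiway cut problems follow from the Steiner tree sparsifier of Pilipczuk et al.~\cite{PPSvL,JPvL}.

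Preserving multiway cuts is not enough for our problem. A solution can profit from \emph{almost} separating the terminals, since a piece that hangs on a few vertices may be turned over or moved through a handle. The profit depends on the arrangement of all these near-separations, and not only on a partition of $T$. We therefore allow every graph as a query.

\begin{definition}
Let $\del_g(G)$ be the least size of a set $S$ with $\eg(G-S)\le g$. A \emph{context} for $(J,T)$ is a graph $R$ with $V(R)\cap V(J)=T$. A terminal network $(J',T)$ is a \emph{$g$-mimicking network} for $(J,T)$ if $\del_g(J\cup R)=\del_g(J'\cup R)$ for every graph $R$ that is a context for both.
\end{definition}

\subsection{Our results}

\begin{theorem}\label{thm:network}
Given a planar terminal network $(J,T)$ and an integer $g$, a planar $g$-mimicking network with $(|T|+g)^{O(1)}$ vertices can be computed deterministically in time polynomial in $|V(J)|+g$.
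\end{theorem}

An arbitrary instance can be split into planar terminal networks, which leads to the kernel.

\begin{theorem}\label{thm:kernel}
\textsc{Genus Vertex Deletion} has a randomized kernel of size $(k+g)^{O(1)}$. The kernelization never errs, and runs in expected polynomial time.
\end{theorem}

\begin{corollary}\label{cor:kernels}
The following problems have randomized polynomial kernels.
\begin{enumerate}
\item \textsc{Euler Genus} parameterized by the genus.
\item \textsc{Vertex Planarization} parameterized by solution size.
\end{enumerate}
\end{corollary}

\emph{Ideas taken from earlier work.} The route from a mimicking network to a kernel follows~\cite{KW,W}. Cutting a plane graph open along a short tree, and thinning out long sequences of nested cycles, follow~\cite{PPSvL,JPvL,JW}. The splitting into planar pieces in Section~\ref{sec:kernel} is an exact version of a lossy step of~\cite{JW}. It uses the irrelevant vertex method~\cite{MS} and the redundant modulators of Agrawal et al.~\cite{AMSZ}. The marking step builds on colour coding~\cite{AYZ} and the partitions of Klein, Plotkin and Rao~\cite{KPR}. It does not use the sparsifier of~\cite{PPSvL}.

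\section{Preliminaries}

A \emph{kernel} of size $f$ maps an instance with parameter $p$ to an equivalent instance whose size and parameter are at most $f(p)$. Input graphs are simple. For a vertex set $U$ we write $N(U)$ for its set of neighbours outside $U$, and $N[U]=U\cup N(U)$. All constants, including those hidden in $O(\cdot)$ and $\Omega(\cdot)$, are absolute.

\subsection{Graphs on surfaces}

We refer to~\cite{MT} for background. Surfaces are closed and connected, \emph{genus} always means Euler genus, and all drawings are piecewise linear.

Let $N$ be a graph, or a compact polyhedron, embedded in a surface $\Sigma$. The boundary circles of a regular neighbourhood of $N$ are its \emph{faces}. Cap them with discs. The total genus of the resulting surfaces is the \emph{genus of the embedding}. It equals the rank of the mod~2 intersection form on the closed curves in $N$. Hence it is at most the genus of $\Sigma$, and it does not grow when we pass to a subspace. Moreover, $N$ embeds in a surface of this genus. If it is zero, we call $N$ \emph{spherical}. We use the following standard facts, in which $\Sigma$ has genus at most $g$.

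\begin{enumerate}[(S1)]
\item Among $g+1$ disjoint subgraphs embedded in $\Sigma$, one is spherical.
\item Attaching an edge or a band raises the genus of an embedding by at most $2$. An edge or a tube between two distinct faces raises it by exactly $2$ if the faces belong to the same component, and by $0$ otherwise.
\item Let $\alpha_1,\dots,\alpha_\rho,\beta_1,\dots,\beta_\rho$ be closed curves in $\Sigma$ such that the intersection number $\alpha_i\cdot\beta_j$ is odd exactly when $i=j$. Then $\rho\le g$, and anything embedded in $\Sigma$ disjointly from all $\alpha_i$ has genus at most $g-\rho$. Indeed, the $\alpha_i$ are independent in $H_1(\Sigma;\mathbb Z_2)$, so their orthogonal complement has dimension at most $g-\rho$.
\item If $G_1$ and $G_2$ share at most two vertices, then $\eg(G_1\cup G_2)\ge\eg(G_1)+\eg(G_2)$~\cite{Richter}. Equality holds if they share at most one.
\item Consider a simple bipartite graph with sides $X$ and $Y$. If it has genus at most $g$ and all degrees in $Y$ are at least $3$, then $|Y|\le2|X|+2g$. If it is planar, all degrees in $Y$ are at least $2$, and each pair in $X$ is the neighbourhood of only $O(1)$ vertices, then it has $O(|X|)$ vertices and edges.
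\end{enumerate}

An embedded tree that meets the rest of a drawing only in its leaves can be \emph{thickened} to a disc that meets the rest only in these leaves. With at most three leaves, their cyclic order on the disc is immaterial.

\begin{lemma}\label{lem:facial}
Let $Z$ be a connected spherical subgraph of an embedded graph $N$. Suppose that $Z$ can be drawn in an annulus bounded by disjoint cycles $C$ and $C'$ of $Z$, and that the rest of $N$ meets $Z$ only in $C'$. Then $C$ can be made to bound a face, by changes confined to $Z$ that do not increase the genus.
\end{lemma}
\begin{proof}
Let $\beta$ be the component of $Z-V(C)$ that contains $C'$. Since $Z$ is spherical, $C$ is two-sided and all edges from $C$ to $\beta$ leave $C$ on the same side. Delete the other components of $Z-V(C)$ and the chords of $C$. Now $C$ bounds a face. In the annulus, the deleted pieces lie in the gaps between consecutive edges from $C$ to $\beta$. So they can be redrawn along the corresponding arcs of $C$, on the side of $\beta$.
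\end{proof}

\subsection{Partitions, sample spaces and walls}

\begin{proposition}[\cite{KPR}]\label{prop:kpr}
There is an integer $\kappa$ such that for a planar graph on $n$ vertices and an integer $j\ge0$ one can list, in time polynomial in $n+2^j$, a sequence of $2^{\kappa j}$ vertex partitions with the following properties. Two vertices in the same part are at distance less than $2^j$ in the graph. Each edge is cut by at most a fraction $\kappa/2^j$ of the partitions.
\end{proposition}

The list consists of the outcomes of the procedure of~\cite{KPR} for all choices of offsets.

\begin{proposition}[\cite{NN}]\label{prop:nn}
In time polynomial in $n+4^\tau$ one can list strings in $\{0,1,2,3\}^n$ such that any prescription of at most $\tau$ positions is met by at least a fraction $4^{-\tau}/2$ of them.
\end{proposition}

The next statement combines treewidth approximation~\cite{FHL}, the polynomial grid theorem~\cite{CC} and the algorithmic flat wall theorem~\cite{KTW}. It is our only use of randomness.

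\begin{proposition}\label{prop:wall}
Given a graph $G$ and integers $r$ and $t$, one can find in expected time polynomial in $|V(G)|+r+t$ either a tree decomposition of width $(r+t)^{O(1)}$, or a $K_t$-minor, or a set $X$ of $t^{O(1)}$ vertices and a flat wall of height $r$ in $G-X$.
\end{proposition}

The \emph{compass} of a subwall is its outer cycle together with the bridge of this cycle in $G-X$ that contains the inner part of the subwall. We use flatness only through the fact that subwalls that lie far apart have disjoint compasses.

\section{Genus-mimicking networks}

This section proves Theorem~\ref{thm:network}. We first cut $J$ open to a disc with a short boundary. In the disc, a solution is certified by a \emph{pattern}: a graph of curves that pass through faces, through deleted vertices, and through some surviving vertices called pins. An optimal pattern turns out to expand, except inside certain thin spindles. So a typical branch point is joined to the boundary by three paths with only logarithmically many pins and branchings. Optimality keeps these paths apart, which allows us to identify the branch point from a logarithmic number of random bits. Once the branch points are marked, the rest of the pattern consists of shortest paths, and everything unmarked can be replaced by grids.

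We may treat the components of $J$ one at a time. By (S4), a component with at most one terminal is mimicked by its terminal set. So assume that $J$ is connected and that $a:=|T|\ge2$. In any context, an optimal solution has at most $a$ vertices in $J$, since it could delete $T$ instead. We fix a drawing of $J$ on the sphere.

\subsection{Cutting the network open}

A \emph{flap} is a union $P$ of terminal-free components of $J-X$, where $|X|=3$, such that $P$ and its edges to $X$ can be drawn in a disc with $X$ on the boundary.

\begin{lemma}\label{lem:flap}
There is a constant $c_0$ such that if $J$ has a flap with more than $c_0$ vertices, then a connected planar $g$-mimicking network with fewer vertices can be found in polynomial time.
\end{lemma}
\begin{proof}
Delete any set of vertices, and consider a remaining component of $P$. Discard it if it has at most one surviving neighbour in $X$, replace it by an edge if it has two, and contract it to a vertex if it has three. This does not change the genus of the whole graph: the new graph is a minor of the old, and the old is recovered by thickening. At most one component has three neighbours, so the outcome is a subgraph of $K_4$.

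An optimal solution has at most three vertices in $P\cup X$. So only the following \emph{signature} of $P$ matters: for each $X'\subseteq X$ and $i\le3$, the set of outcomes obtained by deleting $X'$ and at most $i$ vertices of $P$. There are finitely many signatures. Fix a smallest flap for each, and let $c_0$ bound their sizes. A flap with more than $c_0$ vertices contains one with more than $c_0$ vertices and at most $c_0+1$ components. We find it and its signature by brute force, and replace it. The outcome without deletions is unchanged, so $J$ stays planar and connected.
\end{proof}

The \emph{radial graph} of $J$ has a \emph{node} for each vertex and each face of $J$, and an edge for each corner of a face at a vertex. It is bipartite, and is drawn so that it meets $J$ only in vertices. Each of its faces contains exactly one edge of $J$.

\begin{lemma}\label{lem:fence}
In polynomial time we can pass to a connected plane $g$-mimicking network that has no flap with more than $c_0$ vertices, and find in its radial graph a tree $K\supseteq T$ with $O(a^2(a+g))$ nodes.
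\end{lemma}
\begin{proof}
We maintain a tree $K\supseteq T$ whose leaves are terminals, and decrease $(|V(J)|,|E(J)|,|V(K)|)$ lexicographically. We apply Lemma~\ref{lem:flap} whenever possible.

If $K$ is too large, it has a path $\pi$ without inner terminals or branch nodes whose length is a large multiple of $a(a+g)$. Let $K_1$ and $K_2$ be the subtrees that $\pi$ joins. We may assume that $\pi$ is a shortest path between them. The successive layers of vertices around $K_1$ then contain disjoint nested cycles $C_1,C_2,\dots$ of $J$, each separating $K_1$ from $K_2$. There are $|E(\pi)|/2-O(1)$ of them, and $\pi$ advances from each to the next in two steps. Let $J[i,j]$ be the subgraph drawn in the closed annulus between $C_i$ and $C_j$. It is connected and has no terminals. Call $J[i,i+19]$ a \emph{zone}. The zone is \emph{open} if contracting $C_i$ and $C_{i+19}$ and joining the two new vertices by an edge gives a planar graph, and \emph{closed} otherwise.

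\emph{Some zone $J[i,i+19]$ is open.} Suppose that three disjoint paths cross $J[i+1,i+3]$. The cycle $C_{i+2}$ links each two of them inside the sector between them. With $J[i,i+1]$, $J[i+3,i+19]$ and the added edge, this gives a $K_5$-minor, a contradiction. So $J[i+1,i+3]$ contains a minimal separator $X_1$ between $C_i$ and $C_{i+19}$ with $|X_1|\le2$. Likewise, $J[i+16,i+18]$ contains such a separator $X_2$. Let $L_1$ be the component of $J-X_1$ containing $C_i$, and $L_2$ the component of $J-X_2$ containing $C_{i+19}$.

Contract $L_1$ and $L_2$ to two vertices of degree at most two. Since the zone is open, the result has a drawing in which these two vertices share a face, and this face contains $X_1\cup X_2$. Put $L_1$ and $L_2$ back with their old drawings. This is possible because $X_1$ lies on one face of the subgraph formed by $L_1$ and its edges, namely the face containing $C_{i+4}$, and symmetrically for $X_2$. The path $\pi$ enters that face before it reaches $C_{i+4}$. So in the new drawing, the $38$ edges of $\pi$ between $C_i$ and $C_{i+19}$ can be replaced by at most $8+2+8$, and the rest of $K$ is unaffected.

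\emph{All zones are closed.} Fix a sequence of disjoint zones. For $0\le s\le a+1$, let $I_s$ be the annulus spanned by the middle zone and $s(a+g+1)$ zones on each side. Let $\lambda_s\ge1$ be the maximum number of disjoint paths across $I_s$, capped at $a+1$. These numbers do not increase, so $\lambda_s=\lambda_{s+1}=:\lambda$ for some $s$. Take $\lambda$ disjoint paths across $I_{s+1}$, and an edge $e$ that lies on a cycle of the middle zone and on none of these paths. We claim that $J-e$ mimics $J$.

Let $S$ be optimal for $(J-e)\cup R$, and embed what remains with genus at most $g$. By (S1), $I_{s+1}$ contains on each side of $I_s$ a spherical zone disjoint from $S$. Call them $J[i,j]$ and $J[i',j']$, with $j<i'$. Obtain $N_1$ from the embedded graph by removing everything strictly between $C_j$ and $C_{i'}$. Obtain $N_0$ by removing everything strictly between $C_{i+1}$ and $C_{j'-1}$. By Lemma~\ref{lem:facial}, these last two cycles can be made faces of $N_0$.

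Suppose that $S$ has at least $\lambda$ vertices strictly between $C_j$ and $C_{i'}$. Then $\lambda\le a$, and we replace these vertices by a cut of size $\lambda$ across $I_s$. What is left of $J[i+1,j'-1]$ can be drawn in the two faces, so we have a solution for $J\cup R$ of size at most $|S|$.

Otherwise one of the $\lambda$ paths has a subpath from $C_j$ to $C_{i'}$ that avoids $S$ and runs strictly between these cycles. It starts in a face of the embedded zone $J[i,j]$. Since this zone is closed and spherical, the face misses $C_i$, and is therefore also a face of $N_1$. The subpath ends in another face. By (S2), either $N_1$ has genus at most $g-2$, or the two zones lie in different components of $N_1$. The same holds for $N_0$. So we can join its two faces by a tube and draw $J[i+1,j'-1]-S$ on it. Thus $S$ is a solution for $J\cup R$.
\end{proof}

Cut the sphere along $K$ to obtain a closed disc $\Delta$. Let $D$ and $\Gamma$ be the graphs that $J$ and its radial graph become. The boundary $\partial\Delta$ is a cycle of $\Gamma$ with $m=O(a^2(a+g))$ nodes. A vertex on $K$ may have several \emph{copies} on $\partial\Delta$. Nodes and edges not on $\partial\Delta$ are \emph{interior}. Give the $i$th edge of $\Gamma$ the weight $1+4^{-i}$. Among walks that use each edge at most twice, a lighter walk is then never longer, and walks of equal weight use the same edges.

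\subsection{Patterns}

Fix a context $R$ and an optimal solution for $J\cup R$, and delete from $R$ the vertices of this solution that lie outside $J$. From now on a \emph{solution} is a set $S\subseteq V(J)$ with $\eg((J\cup R)-S)\le g$.

\begin{definition}
A \emph{pattern} is a pair $(S,F)$ with $S\subseteq V(J)$ and $\partial\Delta\subseteq F\subseteq\Gamma$. Its \emph{pins} are the nodes of $F$ that are copies of vertices outside $S$. Its \emph{holes} are the components of $F$ minus the pins. Remove from $\Delta$ a thin open neighbourhood of each hole and its incident edges, tapering to a point at each pin, and call the remaining space $\Omega(S,F)$. Identify the pins that are copies of the same vertex, and attach $R-S$. The pattern is \emph{valid} if the resulting space embeds in a surface of genus at most $g$.
\end{definition}

Thus $\Omega(S,F)$ consists of the faces of $F$, taken as solid pieces that touch only at pins. If the pattern is valid, then every graph drawn in $\Delta$ that meets $F$ only in pins has genus at most $g$ after the same gluing. In particular $S$ is a solution. Conversely, if $S$ is a solution then $(S,\Gamma)$ is valid, since each piece is either a thickened edge of $J-S$ or has at most one pin.

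We call a valid pattern \emph{optimal} if $|S|$ is minimum and, subject to this, $F$ has minimum weight. Then $|S|\le a$.

Validity survives enlarging $S$ or $F$, which gives a subspace. It survives removing from $S$ a vertex with no copy in $F$, and erasing a leaf of $F$ that is not a pin. It also survives the following move.
\begin{quote}
$(*)$ Erase an interior edge $e$ that lies on a cycle with no pin, except possibly an end of $e$.
\end{quote}
Indeed, the inside of the cycle meets the rest in at most that pin. So it can be redrawn in a thin collar of the piece on the outer side of $e$.

Fix an optimal pattern $(S,F)$, write $\Omega=\Omega(S,F)$, and fix an embedding in a surface $\Sigma$ that shows validity. Our aim is to compute, without knowing $R$, a small subgraph of $\Gamma$ that contains $F$. If $\partial\Delta$ has no pin then $F=\partial\Delta$, so assume that it has one. A \emph{branch node} is a node of degree at least three in $F$. A \emph{fan} of an interior node consists of three paths from it to $\partial\Delta$ that share only their start.

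\begin{lemma}\label{lem:basic}
The following hold.
\begin{enumerate}[(i)]
\item $F$ is $2$-connected, and every interior branch node has a fan in $F$.
\item Every hole is a tree. If a hole has two edges to the same pin, then both lie on $\partial\Delta$.
\item A cycle through exactly two pins and two distinct holes bounds a face of $F$. Hence two holes share at most two pins, and two pins share at most two holes.
\item Given a pin $p$ and a hole $h$, at most eight other holes have exactly two pins, one being $p$ and the other an interior pin of $h$.
\end{enumerate}
\end{lemma}
\begin{proof}
(i) Let $H$ be a connected set of interior nodes with at most two neighbours in $F$. If it has none, surround it by a closed curve in $\Omega$, discard the inside, and cap the curve with a disc. If it has one neighbour $z$, discard a disc around $H$ that reaches up to $z$. If $z$ is a pin, also trim one of the two tips with which the surrounding piece now meets $z$. In both cases we obtain, up to homeomorphism, the space of a lighter pattern. So $F$ is $2$-connected.

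Suppose that $H$ has two neighbours $s$ and $t$. Then $H$ lies in a disc that meets the rest of $F$ only in $s$ and $t$. Let $P$ be an $s$--$t$ path through $H$ with the least number $w$ of inner pins. By planar duality, $\Omega$ contains $w$ disjoint arcs across the disc, each separating $s$ from $t$. Discard everything else inside the disc and contract these arcs. The result is the space of the pattern in which $P$ replaces $H$. So $H$ with its edges is a path. Menger's theorem now gives the fans.

(ii) This follows from $(*)$.

(iii) Inside the cycle, the boundary of one of the two holes is an arc in $\Omega$ between the pins. Discard the rest of the inside and thicken the arc. This shows that the inside of the cycle can be erased, so it is empty. If two holes shared three pins, or two pins three holes, then one of the three connections would lie inside the cycle formed by the other two.

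(iv) Otherwise, by (iii), there are five such holes $f_i$ whose second pins $y_i$ are distinct. Number them in their order in the plane. At most one interior edge joins $h$ to $p$. So by symmetry no such edge lies inside the cycle through $p,f_1,y_1,h,y_3,f_3$. Inside this cycle, the boundary of $h$ is an arc from $y_1$ through $y_2$ to $y_3$, and one side of $f_2$ is an arc from $y_2$ to $p$. They form a tree whose leaves are the three pins of the cycle. Thickening it shows that the inside can be erased, a contradiction.
\end{proof}

We call a face as in (iii) a \emph{lens}. The \emph{key nodes} are the boundary nodes, the branch nodes, the pins, and the neighbours of pins in $F$. They divide $F$ into paths called \emph{segments}. The \emph{skeleton} is the simple plane graph of key nodes and segments. For a set of key nodes, neighbourhoods and connectivity refer to the skeleton.

\begin{lemma}\label{lem:shortcycle}
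On a cycle of $F$ with $q$ key nodes, every segment has at most $2q+2$ edges.
\end{lemma}
\begin{proof}
Boundary segments are single edges. For any other segment, add the pins of the cycle to $S$ and erase the segment using $(*)$. Its inner vertex nodes can then leave $S$, so there are at most $q$ of them.
\end{proof}

\subsection{Optimal patterns expand}

\subsubsection{Crossing holes}

A hole $f$ is \emph{inner} if it misses $\partial\Delta$. Its boundary is then a closed curve $\delta_f$ in $\Omega$ through its pins.

Near an interior pin $y$, the space $\Omega$ consists of sectors, and each hole at $y$ is bounded by two rays. Draw a small circle around $y$ in $\Sigma$, and join the two rays of each hole by a chord. Two holes \emph{cross at $y$} if their chords cross. They are \emph{partners at $y$} if, in addition, they share no other pin. Sectors and holes alternate around $y$ in $\Delta$, so the sectors and chords form a single closed chain.

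\begin{lemma}\label{lem:partner}
An inner hole $f$ has a partner at each of its interior pins. If $f$ has exactly two pins and both are interior, then it has two partners at one of them.
\end{lemma}
\begin{proof}
Suppose that $f'$ crosses $f$ at $y$ and shares a second pin with it. Then $f$ and $f'$ bound a lens. Reflect this lens within its image in $\Sigma$. At $y$ this swaps two adjacent rays, which uncrosses $f$ and $f'$ and affects no other pair. So if $f$ has no partner at $y$, we can arrange that nothing crosses $f$ there. The rest of the chain then lies on one side of the chord of $f$, and the angle on the other side is empty. Filling this angle erases the edge from $f$ to $y$, contrary to optimality.

Now let $f$ have exactly two pins, both interior. No other hole has both of them. Otherwise $f$ would border a lens, and erasing $f$ would give a space homeomorphic to $\Omega$ without this lens. Suppose that exactly one hole crosses $f$ at each pin. Then at each pin the chain changes sides exactly once, so the two pieces that border $f$ lie on opposite sides of $\delta_f$ at both pins. In particular $\delta_f$ is two-sided. Cut $\Sigma$ along $\delta_f$, and glue it again by the reflection of $\delta_f$ that fixes the two pins. The Euler characteristic is unchanged, and the two pieces are now glued along their arcs of $\delta_f$. So $f$ can be erased, a contradiction.
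\end{proof}

For a constant $d$ chosen below, a \emph{crossing} is a triple $(f,y,f')$ in which $f$ and $f'$ are inner holes with at most $d$ pins each that are partners at $y$. It lies \emph{in} a set $U$ if $U$ contains $y$ and all key nodes of $f$ and $f'$. Crossings are \emph{separate} if the middle pin of each is not a pin of any hole of another.

\begin{lemma}\label{lem:crossings}
There are constants $c$ and $d$ such that every set $U$ of interior key nodes with $|U|\ge c|N(U)|$ contains $\Omega(|U|)$ separate crossings.
\end{lemma}
\begin{proof}
Let $b=|N(U)|$. Call a hole \emph{enclosed} if all its key nodes lie in $U$, and let $n$ be the number of enclosed holes. Every other hole that meets $N[U]$ contains a node of $N(U)$. Let $Q$ be the planar incidence graph between the holes that meet $N[U]$ and the pins in $N[U]$. It contains all pins of enclosed holes and all holes at pins of $U$. Each pin of $U$ has at least two holes. So by (S5) and Lemma~\ref{lem:basic}(iii), $Q$ has $O(n+b)$ vertices and edges. The other nodes of $N[U]$ span a forest, in which each node of $U$ that is not adjacent to a pin has degree at least three. Hence $|U|=O(n+b)$, and by choosing $c$ large we make $n/b$ as large as we like.

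The \emph{hubs} are the non-enclosed holes of $Q$, the pins in $N(U)$, the vertices of degree more than $d$ in $Q$, and finally the pins shared by two hub holes. By (S5) there are $O(b+(n+b)/d)$ hubs. Call a non-hub hole \emph{good} if it has a non-hub partner at a non-hub pin.

Let $f$ be a non-hub hole that is not good. Each pin $y$ of $f$ gives a hub, namely $y$ itself or a partner of $f$ at $y$. Different pins give different hubs. Contract each non-hub pin into its hub hole, if it has one. Then $f$ is adjacent to all these hubs in a planar graph. If $f$ has only two pins, one of them is a hub, since otherwise Lemma~\ref{lem:partner} would make $f$ good. By Lemma~\ref{lem:basic}(iii) and (iv), each pair of hubs therefore arises from at most eight holes with two pins. By (S5), the number of holes $f$ is linear in the number of hubs.

So for large $d$ and $c$, at least $n/2$ holes are good. Each gives a crossing in $U$ whose three members have degree at most $d$ in $Q$. Each such crossing conflicts with $O(1)$ others, so a constant fraction of them are separate.
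\end{proof}

A crossing is \emph{clean} if $\delta_f$ and $\delta_{f'}$ meet in $\Sigma$ only at $y$. This fails only if $f$ and $f'$ have boundary pins that are different copies of the same vertex.

\begin{lemma}\label{lem:rank}
Among any $\rho$ separate clean crossings $(f_i,y_i,f'_i)$ we can choose $\rho/4^d$ so that $\delta_{f_i}\cdot\delta_{f'_j}$ is odd exactly when $i=j$.
\end{lemma}
\begin{proof}
Colour the vertices of $J$ red and blue at random. Keep a crossing if, apart from $y_i$, the pins of $f_i$ are red and those of $f'_i$ are blue. For kept crossings with $i\ne j$, the curves $\delta_{f_i}$ and $\delta_{f'_j}$ are disjoint. For $i=j$ they cross once.
\end{proof}

\begin{lemma}\label{lem:size}
$F$ has at most $M$ nodes, for some $M=(a+g)^{O(1)}$ that does not depend on $R$.
\end{lemma}
\begin{proof}
A segment has at most $2a+2$ edges, so it suffices to count key nodes. By Lemma~\ref{lem:crossings}, applied to all interior key nodes, it suffices to bound a family of separate crossings. By Lemma~\ref{lem:rank} and (S3), $O(g)$ of them are clean. We show that for any two copies $p$ and $q$ of a vertex $v$, only $O(a+g)$ of them have $p$ on $f$ and $q$ on $f'$.

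These crossings give internally disjoint $p$--$q$ paths $r_1,r_2,\dots$, numbered in planar order, with middle pins $y_1,y_2,\dots$. Put $\ell=c_0+6$, and call the disc between $r_i$ and $r_{i+\ell}$ a \emph{stretch}. If there are too many paths, we find $g+1$ stretches that share only $p$ and $q$, contain no vertex of $S$, and contain no hole with both $p$ and $q$ as pins. Let $Z$ be the part of $\Omega$ in such a stretch, with its tips at $p$ and $q$ cut off. No hole has two edges to $\{p,q\}$ within the stretch. So $Z$ is connected, as is its part between any two of the paths.

By (S3), in one of these stretches every closed curve in $Z$ has even intersection with every closed curve in the part of $\Omega$ in that stretch, where $p$ and $q$ are identified. Then $Z$ is spherical, and all its tips lie on one face. Say that this stretch runs from $r_0$ to $r_\ell$, and let $Z'$ be the part of $Z$ between $r_2$ and $r_{\ell-2}$. Take arcs $\alpha$ from $y_2$ to $y_0$ and $\beta$ from $y_{\ell-2}$ to $y_\ell$ in the remaining parts of $Z$. The part between $r_0$ and $r_1$ is connected, misses $Z'$, and contains $y_0$ and a tip. So $\alpha$, and likewise $\beta$, leaves $Z'$ in the face that has all the tips of $Z'$.

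Suppose that $\alpha$ and $\beta$ separate two tips along this face. Then there is a tree that thickens to a disc with corners $y_0,v,y_\ell,v$ in this order. So the inside of the stretch can be erased, contrary to optimality. Otherwise $Z'$ together with $v$ can be drawn in the plane with $v$, $y_2$ and $y_{\ell-2}$ on one face. Then the part of $J$ between $r_2$ and $r_{\ell-2}$ is a flap with at least $\ell-5>c_0$ vertices, again a contradiction.
\end{proof}

\subsubsection{Spindles}

The \emph{attachments} of a cycle are its nodes that have an edge into its inside. A \emph{rung} is a path of $F$ between two pins with at most $c_1:=4d+3$ key nodes. A crossing $(f,y,f')$ gives a rung between any other pin of $f$ and any other pin of $f'$. The following bound does not depend on $g$, which is what keeps $g$ out of the exponent.

\begin{lemma}\label{lem:reset}
Let $C$ be a cycle of $F$ with at most $b$ attachments, and let $U$ be a set of key nodes strictly inside $C$ with $|N(U)|\le b$. Suppose that no rung with both ends on $C$ has all its inner key nodes in $U$. Then $|U|=O(b)$.
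\end{lemma}
\begin{proof}
Suppose that $|U|/b$ is large, and take $\Omega(|U|)$ separate crossings in $U$. By assumption, one hole of each has no pin on $C$. Call it $f_i$. All its pins are interior, so the crossing is clean. By Lemma~\ref{lem:rank} and (S3), anything in $\Sigma$ that avoids the curves $\delta_{f_i}$ has genus at most $g-4b$.

Obtain $F'$ by erasing the inside of $C$, which becomes a single piece $\Phi$ of $\Omega(S,F')$. Keep of $\Phi$ only a thin strip along each arc of $C$ between consecutive attachments, and a small sector at each attachment that is a pin. What remains of $\Omega(S,F')$ is a subspace of $\Omega$ that avoids the curves $\delta_{f_i}$. We restore $\Phi$ by joining a new disc to these at most $2b$ parts by bands. By (S2), the pattern $(S,F')$ is valid, a contradiction.
\end{proof}

Many parallel rungs between two pins cannot be excluded, so we set them aside. A \emph{spindle} is a closed disc bounded by two rungs with common ends $p$ and $q$, such that $p$ and $q$ are branch nodes and each key node in the disc lies on a $p$--$q$ path in the disc with at most $c_2$ key nodes. The constant $c_2$ is fixed in the next proof. Choose spindles with disjoint interiors that have as many key nodes as possible in their interiors. Obtain $F^-$ from $F$ by removing these interiors. Then $F^-$ is $2$-connected. Its key nodes are those inherited from $F$.

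\begin{lemma}\label{lem:expand}
In the skeleton of $F^-$, every set $U$ of interior key nodes satisfies $|U|=O(|N(U)|)$.
\end{lemma}
\begin{proof}
We first show that a cycle $C$ of $F^-$ with $b$ attachments in $F^-$ has $O(b)$ key nodes of $F^-$ inside. At most $b$ spindles inside $C$ share an edge with it, so $C$ has $O(b)$ attachments in $F$. Take a maximal family of internally disjoint rungs that have their ends on $C$ and otherwise lie strictly inside it. By planarity they have $O(b)$ different pairs of ends.

Let $r_1,\dots,r_t$ be the rungs with ends $p$ and $q$, in planar order. For $2\le i\le t-2$, apply Lemma~\ref{lem:reset} to the cycle $r_{i-1}\cup r_{i+2}$ and the key nodes strictly between $r_i$ and $r_{i+1}$. A rung that violates its hypothesis would join $p$ to $q$ and extend the family. So there are $O(1)$ such nodes. By $2$-connectivity, each lies on a $p$--$q$ path between $r_i$ and $r_{i+1}$. Hence for $t\ge4$ the disc between $r_2$ and $r_{t-1}$ is a spindle, for a suitable $c_2$.

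The rungs $r_1,r_2,r_{t-1},r_t$ have $O(b)$ key nodes in total over all pairs. By Lemma~\ref{lem:reset} and maximality, only $O(b)$ further key nodes inside $C$ lie outside the new spindles. The new spindles could replace the chosen ones inside $C$, so the claim follows.

Next let $U$ be connected. Remove $U$ and its segments from $F^-$, and take the block that contains $\partial\Delta$. Then $U$ lies in a face of this block, bounded by a cycle $C$. Each attachment of $C$ either belongs to $N(U)$ or cuts a part off the block. By $2$-connectivity, such a part contains a node of $N(U)$. So $C$ has at most $|N(U)|$ attachments, and the bound holds.

A general $U$ splits into components, each with at least two neighbours. Consider the components that have the same two neighbours. All but the outer two lie inside a cycle with two attachments, so there are $O(1)$ of them. By (S5), the neighbourhoods of all components have total size $O(|N(U)|)$.
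\end{proof}

\begin{lemma}\label{lem:fan}
If a key node $x$ has a fan in $F^-$, then it has one with $O(\log M)$ key nodes.
\end{lemma}
\begin{proof}
Split each node $v$ of the skeleton of $F^-$ into $v^-$ and $v^+$, joined by an arc of capacity one. Give the other arcs infinite capacity. The source is $x^+$, and the sinks are the nodes $v^+$ with $v\in\partial\Delta$. It suffices to show that a flow along at most two paths has an augmenting path of length $O(\log M)$.

Let $U_i$ be the set of nodes $v$ for which $v^+$ is within residual distance $i$ of $x^+$. Suppose that $U_i$ has no boundary node. Let $v\in N(U_i)$. If $v$ carries no flow, then $v\in U_{i+2}$. Otherwise its predecessor on its flow path lies in $U_{i+2}$. Either this predecessor is not in $U_i$, or the path leaves $U_i$ here. The paths leave $U_i$ at most two more times than they re-enter it, and the node before a re-entry lies in $U_{i+2}\setminus U_i$. Hence
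\[
|N(U_i)|\le 2+3\,|U_{i+2}\setminus U_i|.
\]
Also $U_{i+2}\neq U_i$, since an augmenting path exists. By Lemma~\ref{lem:expand}, the sets $U_i$ grow exponentially until they reach the boundary.
\end{proof}

\subsection{The marking step}

Let $\Lambda=\lceil\log_2M\rceil$. Consider a fan $Y$ of a node $x$ in $F$ with $q=O(\Lambda)$ key nodes, whose paths meet $\partial\Delta$ only at their ends. Its \emph{arms} are the three paths without $x$. For a node $u$ of an arm, let $\mu(u)$ be the distance in $\Gamma$ from $u$ to the rest of $Y$, that is, to $x$ and the other two arms. Let $n(t)$ be the number of nodes $u$ with $\mu(u)\le t$.

\begin{lemma}\label{lem:spread}
$\sum_{j=0}^{\Lambda+2}n(2^j)/2^j=O(\Lambda)$.
\end{lemma}
\begin{proof}
Fix $t\ge1$ and one path of $Y$. Divide each of its segments of length at least $4t$ into \emph{blocks} with between $4t$ and $8t$ edges. Number the blocks $B_1,B_2,\dots$ starting from $x$. Call a block \emph{bad} if it has a node $u$, other than its first, with $\mu(u)\le t$.

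Take $p$ bad blocks $B_i$ whose indices $i\ge2$ have the same parity. For each, add a shortcut of length at most $t$ from such a node $u$ to the rest of $Y$, and remove the interior of $B_{i-1}$ except where a shortcut uses it. The modified fan is connected, since the portion that follows $B_{i-1}$ contains $B_i$. Add to $S$ the pins of $Y$ and the vertex nodes of the shortcuts. Every removed path then lies on a cycle without pins, so by $(*)$ the new pattern is valid. A removed block has at least $2t-1$ inner vertex nodes, and a shortcut has at most $t/2$. Thus $|S|$ changes by at most $q-pt/2$, which gives $p\le2q/t$.

So there are at most $1+4q/t$ bad blocks. This arm contributes to $n(t)$ at most $8t+32q$ plus the total length of its segments shorter than $4t$. A segment of length $\ell$ contributes $\sum_{2^j>\ell/4}\ell/2^j\le8$ to the sum in the statement. Hence the sum is $O(\Lambda+q)$.
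\end{proof}

Consider a partial colouring of $\Gamma$ with colours $1,2,3$, and a set $Z$ of nodes. A \emph{centre for $Z$} is an uncoloured node adjacent to three different monochromatic components that all meet $Z$. Contracting these components and applying (S5) shows that there are at most $2|Z|$ centres.

\begin{lemma}\label{lem:mark}
In polynomial time we can compute a set of $M^{O(1)}$ nodes, independent of $R$, that contains every key node with a fan in $F^-$.
\end{lemma}
\begin{proof}
For a seed $\sigma\in\{0,\dots,2^{\kappa\Lambda}-1\}$ and each scale $j\in\{0,\dots,\Lambda\}$, take partition number $\sigma\bmod2^{\kappa j}$ of $\Gamma$ from Proposition~\ref{prop:kpr}. Call its parts \emph{clusters}. At scale $0$ they are single nodes. A labelling of the clusters of all scales by $\{0,1,2,3\}$ defines a colouring: a node receives the first nonzero label among its clusters, read from scale $\Lambda$ downwards. If all these labels are zero, the node is uncoloured.

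Let $Y$ be a fan of $x$ from Lemma~\ref{lem:fan}. Call a cluster that meets $Y$ \emph{mixed} if it contains $x$ or meets two arms. Call a cluster \emph{needed} if it contains $x$, or contains a node of an arm all of whose clusters at higher scales are mixed. Suppose that each needed cluster has label $0$ if it is mixed, and otherwise has the number of the arm it meets. Then arm $i$ gets colour $i$ and $x$ is uncoloured. So $x$ is a centre for $\partial\Delta$.

We count the needed clusters at scale $j$. Apart from the cluster of $x$, each contains a node $u$ with $\mu(u)<2^{j+1}$. Cut each arm into consecutive subpaths with $2^j$ nodes, the last possibly shorter. A full subpath that contains such a node has $\mu\le2^{j+2}$ throughout. So at most $3+n(2^{j+2})/2^j$ subpaths contain one. On average over $\sigma$, each subpath meets at most $1+\kappa$ clusters. By Lemma~\ref{lem:spread}, some seed has at most $\tau=O(\log M)$ needed clusters over all scales.

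Run through all pairs of a seed and a labelling from Proposition~\ref{prop:nn}. The node $x$ is a centre for at least a fraction $\varepsilon=2^{-\kappa\Lambda}4^{-\tau}/2$ of the pairs. Output all nodes with this property. Each pair has at most $2m$ centres, so we output at most $2m/\varepsilon=M^{O(1)}$ nodes.
\end{proof}

\begin{lemma}\label{lem:branch}
In polynomial time we can compute a set $Z$ of $M^{O(1)}$ nodes, independent of $R$, that contains all branch nodes of $F$.
\end{lemma}
\begin{proof}
Start with $\partial\Delta$ and the set of Lemma~\ref{lem:mark}. For a large constant $c_3$, perform $2c_3$ rounds. In a round, add to $Z$ each node $z$ for which $\Gamma$ has both of the following paths:
\begin{itemize}
\item a path of length at most $c_3$ between two nodes of $Z$, with $z$ as an inner node;
\item a path of length at most $M$ from $z$ to $\partial\Delta$ that meets the first path only in $z$.
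\end{itemize}
This can be tested in polynomial time. To count these nodes, let each node independently be uncoloured, have colour $1$, or have colour $2$, with probability $1/M$ each, and have colour $3$ otherwise. Each new node $z$ is a centre for $Z$ with probability $\Omega(M^{-c_3-1})$. So a round multiplies $|Z|$ by $M^{O(1)}$.

Suppose that a branch node $x\notin Z$ lies on a path of $F$ of length at most $c_3$ between two nodes of $Z$. Shorten the path so that only its ends are in $Z$. By Lemma~\ref{lem:basic}(i), some path of $F$ from $x$ to $\partial\Delta$ avoids these ends. Its last node on the short path is added in the next round. Hence $x$ is added within $c_3$ rounds. It remains to find such short paths.

First let $x$ be an interior branch node that lies in $F^-$ but has no fan there. By Menger's theorem, $x$ lies in a connected set $U$ of interior key nodes of $F^-$ with only two neighbours $s$ and $t$ in $F^-$. Choose $U$ maximal. If $s$ lay in such a set $U'$, then $U\not\subseteq U'$, so each of $U$ and $U'$ would contain a neighbour of the other. Then $U\cup U'$ would have at most two neighbours, contrary to maximality. So each of $s$ and $t$ is on $\partial\Delta$ or has a fan in $F^-$, and is in $Z$ from the start.

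By Lemma~\ref{lem:expand}, $|U|=O(1)$. By $2$-connectivity there is an $s$--$t$ path $P$ through $U$ that contains $x$. In $F$, some path from $x$ to $\partial\Delta$ avoids $s$ and $t$, and it must leave $U$ through a spindle. So the boundary of some spindle has a node in $U$ and a key node outside $N[U]$. It therefore contains an $s$--$t$ path that avoids $U$. With $P$ this forms a cycle with $O(1)$ key nodes, and $P$ has length $O(1)$ by Lemma~\ref{lem:shortcycle}. Thus all branch nodes in $F^-$ are in $Z$ after $c_3$ rounds.

Now let $x$ lie inside a spindle. Its ends $p$ and $q$ are in $Z$ after $c_3$ rounds, and $x$ lies on a $p$--$q$ path with at most $c_2$ key nodes. Each segment of this path lies on a cycle within the union of the path and the boundary of the spindle. By Lemma~\ref{lem:shortcycle}, the path has length $O(1)$.
\end{proof}

\subsection{Completing the result}

Let $B$ be the union of $\partial\Delta$ and a shortest path to $\partial\Delta$ from each node of $Z$ within distance $M$ of it. Then $B$ is connected and contains all branch nodes of $F$. For a face $\Phi$ of $B$, let $\Gamma_\Phi$ be the part of $\Gamma$ in $\Phi$, with the boundary walk of $\Phi$ opened up to a cycle. For each two nodes of this cycle, take a lightest path between them in $\Gamma_\Phi$, and add it to $B$ if it has at most $M$ edges. Call the result $\Gamma^*$. It has size $M^{O(1)}$ and does not depend on $R$.

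\begin{lemma}\label{lem:chords}
$F\subseteq\Gamma^*$.
\end{lemma}
\begin{proof}
The edges of $F$ inside $\Phi$ form \emph{chords}: paths between boundary nodes of $\Gamma_\Phi$ whose inner nodes have degree two in $F$. Suppose that some chord is not the chosen lightest path between its ends. Then a subpath $P$ of a chord and a lightest path $P'$ with the same ends form a cycle in $\Gamma_\Phi$. Choose this cycle with minimal inside. A chord that entered the inside would enter and leave through $P'$, and give a smaller such cycle. So the inside is disjoint from $F$.

The path $P'$ is strictly lighter than $P$ and no longer, so it has no more inner vertex nodes. Select as many of them as $P$ has inner pins, or all of them if there are fewer. Replace $P$ by $P'$ in $F$. In $S$, replace the inner vertex nodes of $P$ by the unselected inner vertex nodes of $P'$. This does not increase $|S|$.

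To see that the new pattern is valid, slide $P$ across the empty inside until it runs just beside $P'$, with one of its pins next to each selected node. This changes $\Omega$ by a homeomorphism. For each selected node that is a pin of the new pattern, contract the short arc in $\Omega$ from it to the neighbouring pin of $P$. The arcs form a forest, so the result still embeds in $\Sigma$. It contains the space of the new pattern, up to homeomorphism. This contradicts optimality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:network}]
Close the disc again along $K$, so that $\Gamma^*$ becomes a connected graph on the sphere. We build $J'$ from its vertex nodes, which include $T$, by placing a cylindrical grid in each face. The grid has $3(a+g+1)$ concentric rings. For each corner of the face at a vertex node, it has $a+3$ consecutive spokes that cross all rings and end in that vertex. The graph $J'$ is planar and has $(a+g)^{O(1)}$ vertices.

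Fix a context, and take an optimal pattern $(S,F)$ as above. Then $S\subseteq V(J')$. By Lemma~\ref{lem:chords}, the graph $J'-S$, cut open along $K$, meets $F$ only in pins. Hence $\del_g(J'\cup R)\le\del_g(J\cup R)$.

Conversely, let $S'$ be optimal for $J'\cup R$, and embed what remains with genus at most $g$. The set $S'$ has at most $a$ vertices in $J'$. So in each grid, every corner has three spokes whose grid vertices avoid $S'$. By (S1), some three consecutive rings avoid $S'$ and form, with the intact spokes, a spherical subgraph. This subgraph is a subdivision of a $3$-connected planar graph. So the outward spokes all leave its middle ring on the same side.

Keep of the grid only this ring and one outward spoke for each surviving corner. The ring now bounds a face. Draw in it the part of $J-S'$ that lies in the corresponding face of $\Gamma^*$, with the corners at the ends of the spokes, and contract the spokes. Doing this for all grids embeds $(J\cup R)-S'$ with genus at most $g$.
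\end{proof}

\section{Kernelization consequences}\label{sec:kernel}

Let $(G,k,g)$ be an instance of \textsc{Genus Vertex Deletion}, and put $h=k+g+1$. In this section a \emph{solution} is a set $S$ with $|S|\le k$ and $\eg(G-S)\le g$. We may assume that $k,g\le|V(G)|^2$.

\subsection{Reducing the treewidth}

\begin{lemma}\label{lem:tw}
In expected polynomial time we can reject the instance, or reduce it to an equivalent instance with no larger parameters and find a tree decomposition of it of width $h^{O(1)}$.
\end{lemma}
\begin{proof}
Apply Proposition~\ref{prop:wall} with $t=k+g+6$ and with $r$ a large polynomial in $h$. If we get a $K_t$-minor we reject, since $\eg(K_{g+6})>g$. Suppose that we get a set $X$ and a flat wall. Take $h$ large subwalls with disjoint compasses. If no compass is planar, we reject. Otherwise draw a planar one with its outer cycle on the outer face. In its wall take $h|X|+1$ disjoint subwalls. Well inside each of them take $|X|+1$ small subwalls that lie far apart, each with $2h$ disjoint nested cycles around a central vertex.

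Suppose that the disc of some small subwall contains no neighbour of $X$. We delete its central vertex $v$. To see that this is safe, take a solution $S$ for $G-v$ and an embedding of $G-v-S$. The $2h$ cycles bound $h$ disjoint annuli, and one of them is spherical and avoids $S$. Remove everything inside its inner cycle, make this cycle a face by Lemma~\ref{lem:facial}, and redraw the inside there together with $v$.

Otherwise each of the $h|X|+1$ subwalls has a vertex $x\in X$ with neighbours in the discs of two of its small subwalls. The subgraph in its disc together with $x$ is nonplanar, since a wall has a unique plane drawing. Some $x$ occurs $h$ times, and by (S4) it lies in every solution. We delete $x$ and decrease $k$, rejecting if $k$ becomes negative. In both cases we then start again.
\end{proof}

\subsection{Splitting into planar pieces}

We use a standard greedy argument. Suppose that we have a tree decomposition of width $w$, and a property of connected vertex sets that is testable in polynomial time and inherited by connected supersets. Then we can find either $p$ disjoint sets with the property, or at most $p(w+1)$ vertices that meet all such sets. Indeed, repeatedly take a deepest bag whose subtree contains such a set, record the set and the bag, and discard the vertices of the subtree.

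\begin{lemma}\label{lem:split}
In polynomial time we can reject the instance of Lemma~\ref{lem:tw}, or find sets $W\subseteq U\subseteq V(G)$ of size $h^{O(1)}$ with the following property. For every solution $S$ and every component $C$ of $G-U$, the set $Y=(N(C)\cap W)\setminus S$ has at most two vertices, and the graph
\[
J_{C,Y}=G[(N[C]\setminus W)\cup Y]
\]
is planar.
\end{lemma}
\begin{proof}
For a set $Y$ of at most two vertices, apply the greedy argument with $p=h$ to the connected sets $C$ in $G-Y$ for which $G[C\cup Y]$ is nonplanar. If we find $h$ disjoint ones, then every solution meets $Y$ by (S4), and we put $H_Y=\emptyset$. If this happens for $Y=\emptyset$, we reject. Otherwise let $H_Y$ be the hitting set found. Let $W$ be the union of $H_\emptyset$, the sets $H_{\{x\}}$ for $x\in H_\emptyset$, and the sets $H_{\{x,y\}}$ for $x\in H_\emptyset$ and $y\in H_{\{x\}}$.

Let $S$ be a solution, let $Y\subseteq W\setminus S$ with $|Y|\le2$, and let $C'$ be a component of $G-W$. We claim that $G[C'\cup Y]$ is planar. This is clear if $Y$ misses $H_\emptyset$. Otherwise take $x\in Y\cap H_\emptyset$. Since $x\notin S$, the graph $G-H_{\{x\}}$ consists of planar graphs glued at $x$, so we are done if $Y$ misses $H_{\{x\}}$. In the remaining case $Y=\{x,y\}$ with $y\in H_{\{x\}}$, and the claim holds by the choice of $H_Y$.

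Next, for each triple in $W$, apply the greedy argument with $p=k+2g+7$ to the connected sets in $G-W$ that are adjacent to all three vertices. If we find $p$ disjoint ones, then every solution meets the triple by (S5). Otherwise we get a hitting set. Let $U$ consist of $W$ and all these hitting sets. This gives the bound on $|Y|$. The set $N[C]\setminus W$ lies in one component of $G-W$, so planarity follows from the claim.
\end{proof}

\begin{lemma}\label{lem:few}
We may assume in addition that $G-U$ has $h^{O(1)}$ components.
\end{lemma}
\begin{proof}
Let $\nu=k+2|U|+2g+7$. For each triple $Y\subseteq U$, mark $\nu$ components $C$ with $Y\subseteq N(C)$, or all of them if there are fewer. For $|Y|\le2$ and $Y\subseteq N(C)$, call $C$ \emph{light} for $Y$ if $G[C\cup Y]$ is planar after $Y$ is made a clique, and \emph{heavy} otherwise. Mark up to $\nu$ light and up to $\nu$ heavy components for each such $Y$. We show that an unmarked component $C$ can be deleted. After a deletion we compute $W$ and $U$ again.

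Let $S$ be a solution for $G-C$, and let $Y=N(C)\setminus S$. By (S5) and the marking for triples, $|Y|\le2$. If $C$ were heavy for $Y$, then $2g+2$ marked heavy components would avoid $S$. Any two of them form a nonplanar graph with $Y$, which contradicts (S4). So $C$ is light, and we are done if $|Y|\le1$.

Let $Y=\{u,v\}$. By (S5), at most $2|U|+2g$ components that avoid $S$ have three neighbours outside $S$. So some marked light component $C'$ avoids $S$ and has $N(C')\setminus S=Y$. Keep of $C'$ only a $u$--$v$ path, thicken it, and draw both $C$ and $C'$ in the resulting disc. Thus $S$ is a solution for $G$.
\end{proof}

\subsection{The kernel}

\begin{proof}[Proof of Theorem~\ref{thm:kernel}]
Apply Lemmas~\ref{lem:tw}--\ref{lem:few}. Consider each component $C$ of $G-U$ and each $Y\subseteq N(C)\cap W$ such that $|Y|\le2$ and $J_{C,Y}$ is planar. By Theorem~\ref{thm:network}, compute a $g$-mimicking network $J'_{C,Y}$ for $J_{C,Y}$, where the terminals are the vertices outside $C$. Store these networks, the sets $N(C)$ and $W$, and the graph $G[U]$. This takes $h^{O(1)}$ bits.

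Call a set $S_0\subseteq W$ \emph{admissible} if for each $C$ we have stored a network for $Y_C=(N(C)\cap W)\setminus S_0$. In that case $G-S_0$ is the union of $G[U\setminus S_0]$ and the graphs $J_{C,Y_C}$, each of which meets the rest only in its terminals. Replace them one at a time by the graphs $J'_{C,Y_C}$, and call the result $G'(S_0)$. Then $\del_g(G'(S_0))=\del_g(G-S_0)$. By Lemma~\ref{lem:split}, $S\cap W$ is admissible for every solution $S$. So the instance is positive if and only if some admissible $S_0$ satisfies
\[
|S_0|+\del_g(G'(S_0))\le k.
\]
This is an NP property of the stored data. \textsc{Vertex Planarization} is NP-complete~\cite{LY}, so the data can be converted into an equivalent instance of it of size $h^{O(1)}$. This is also an instance of \textsc{Genus Vertex Deletion}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:kernels}]
The second item is the case $g=0$ of the proof above. For the first, take $k=0$. If $\emptyset$ is not admissible we reject. Otherwise $G'(\emptyset)$ has $(g+1)^{O(1)}$ vertices, and it has genus at most $g$ if and only if $G$ does.
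\end{proof}

\section{Discussion}

We have shown that planar terminal networks have genus-mimicking networks of polynomial size, and that vertex deletion to Euler genus $g$ has a kernel of size polynomial in $k+g$. We made no attempt to control the exponent, which is large. Randomness enters only through Proposition~\ref{prop:wall}, so a deterministic version of that statement would make the kernel deterministic.

The proof does not cover orientable genus. The regluing in Lemma~\ref{lem:partner} and the bands in Lemma~\ref{lem:reset}, among other steps, can destroy orientability. Does orientable genus have a polynomial kernel, even for $k=0$? Nor does the proof cover edge deletion, because Lemmas~\ref{lem:shortcycle} and~\ref{lem:spread} need to delete pins.

Finally, one would like a polynomial kernel for vertex deletion to every minor-closed class. The obstacle for our method is move $(*)$, which hands an enclosed area over to a neighbouring piece. This is harmless on a surface. It need not be harmless if the area contains neighbours of apex vertices or small nonplanar parts.

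\begin{thebibliography}{99}
\bibitem{AMSZ} A.~Agrawal, P.~Misra, S.~Saurabh, and M.~Zehavi. Interval vertex deletion admits a polynomial kernel. In \emph{SODA}, 2019.
\bibitem{AYZ} N.~Alon, R.~Yuster, and U.~Zwick. Color-coding. \emph{J. ACM}, 42(4), 1995.
\bibitem{CC} C.~Chekuri and J.~Chuzhoy. Polynomial bounds for the grid-minor theorem. \emph{J. ACM}, 63(5), 2016.
\bibitem{ESW} E.~Eiben, R.~Sharma, and M.~Wahlstr\"om. Quasi-polynomial-sized vertex multicut-mimicking networks and kernelization for Vertex Multiway Cut. arXiv:2611.07880, 2026.
\bibitem{FHL} U.~Feige, M.~Hajiaghayi, and J.~R. Lee. Improved approximation algorithms for minimum weight vertex separators. \emph{SIAM J. Comput.}, 38(2), 2008.
\bibitem{FLMS} F.~V. Fomin, D.~Lokshtanov, N.~Misra, and S.~Saurabh. Planar $\mathcal F$-deletion: Approximation, kernelization and optimal FPT algorithms. In \emph{FOCS}, 2012.
\bibitem{FLSZ} F.~V. Fomin, D.~Lokshtanov, S.~Saurabh, and M.~Zehavi. \emph{Kernelization: Theory of Parameterized Preprocessing}. Cambridge University Press, 2019.
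\bibitem{GJLS} A.~C. Giannopoulou, B.~M.~P. Jansen, D.~Lokshtanov, and S.~Saurabh. Uniform kernelization complexity of hitting forbidden minors. \emph{ACM Trans. Algorithms}, 13(3), 2017.
\bibitem{HD} P.~Hlin\v{e}n\'y and M.~Der\v{n}\'ar. Crossing number is hard for kernelization. In \emph{SoCG}, 2016.
\bibitem{JLS} B.~M.~P. Jansen, D.~Lokshtanov, and S.~Saurabh. A near-optimal planarization algorithm. In \emph{SODA}, 2014.
\bibitem{JPvL} B.~M.~P. Jansen, M.~Pilipczuk, and E.~J. van Leeuwen. A deterministic polynomial kernel for odd cycle transversal and vertex multiway cut in planar graphs. In \emph{STACS}, 2019.
\bibitem{JW} B.~M.~P. Jansen and M.~W{\l}odarczyk. Lossy planarization: A constant-factor approximate kernelization for planar vertex deletion. In \emph{STOC}, 2022. arXiv:2202.02174.
\bibitem{KTW} K.~Kawarabayashi, R.~Thomas, and P.~Wollan. A new proof of the flat wall theorem. \emph{J. Combin. Theory Ser. B}, 129, 2018.
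\bibitem{KPR} P.~Klein, S.~A. Plotkin, and S.~Rao. Excluded minors, network decomposition, and multicommodity flow. In \emph{STOC}, 1993.
\bibitem{KP} T.~Kociumaka and M.~Pilipczuk. Deleting vertices to graphs of bounded genus. \emph{Algorithmica}, 81, 2019.
\bibitem{KW} S.~Kratsch and M.~Wahlstr\"om. Representative sets and irrelevant vertices: New tools for kernelization. \emph{J. ACM}, 67(3), 2020.
\bibitem{LY} J.~M. Lewis and M.~Yannakakis. The node-deletion problem for hereditary properties is NP-complete. \emph{J. Comput. Syst. Sci.}, 20(2), 1980.
\bibitem{MS} D.~Marx and I.~Schlotter. Obtaining a planar graph by vertex deletion. \emph{Algorithmica}, 62, 2012.
\bibitem{Mohar} B.~Mohar. A linear time algorithm for embedding graphs in an arbitrary surface. \emph{SIAM J. Discrete Math.}, 12(1), 1999.
\bibitem{MT} B.~Mohar and C.~Thomassen. \emph{Graphs on Surfaces}. Johns Hopkins University Press, 2001.
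\bibitem{NN} J.~Naor and M.~Naor. Small-bias probability spaces: Efficient constructions and applications. \emph{SIAM J. Comput.}, 22(4), 1993.
\bibitem{PPSvL} M.~Pilipczuk, M.~Pilipczuk, P.~Sankowski, and E.~J. van Leeuwen. Network sparsification for Steiner problems on planar and bounded-genus graphs. \emph{ACM Trans. Algorithms}, 14(4), 2018.
\bibitem{Richter} R.~B. Richter. On the Euler genus of a 2-connected graph. \emph{J. Combin. Theory Ser. B}, 43(1), 1987.
\bibitem{W} M.~Wahlstr\"om. Quasipolynomial multicut-mimicking networks and kernels for multiway cut problems. \emph{ACM Trans. Algorithms}, 18(2), 2022. arXiv:2002.08825.
\end{thebibliography}

\end{document}
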